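\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[all,cmtip]{xy}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Kb}{\overline{K}}
\newcommand{\s}{\mathcal}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\BdR}{B_{\mathrm{dR}}}
\newcommand{\Bcris}{B_{\mathrm{cris}}}
\newcommand{\gauss}{\mathsf{g}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
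\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{question}{Question}[section]

\begin{document}
\title{Wild Local Monodromy in Abelian Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth closed subvariety of a semi-abelian variety $G$ over a
$p$-adic field, with $p$ odd. We compute the local monodromy on the
$\ell$-adic cohomology of the $p$-power division covers of $X$, for a set of
characters of density one. The answer is a stationary phase formula, indexed
by the zeros of a Hodge--Tate differential. It requires no hypothesis on the
reduction of $X$ or $G$. When $G$ is a torus or an abelian variety with
potentially good reduction, we prove a converse: if $X$ has trivial
stabilizer, then the wild local monodromy determines $X$. This gives an
anabelian theorem over $p$-adic fields for a class of varieties of arbitrary
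dimension, many of which have abelian geometric fundamental group.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This article is about the action of wild inertia on the $\ell$-adic
cohomology of a tower of abelian covers. Let $p$ be an odd prime, $K$ a finite
extension of $\Q_p$, and $G$ a semi-abelian variety over $K$. Let $X\subset G$
be a smooth, closed, geometrically connected subvariety of dimension $d$. The
covers are defined by the cartesian diagrams
$$
\xymatrix{
X_n \ar[r]\ar[d] & G\ar[d]^{[p^n]}\\
X\ar[r] & G.}
$$
When the base is a complex disk, Nori and Patel bound the eigenvalues of local
monodromy on all division covers at once \cite[\S6]{NP}. A single normal
crossings model of $X$ serves the whole tower, because all ramification is
tame. Over $K$ the covers $X_n$ are wildly ramified along the special fiber,
and their reductions acquire new components as $n$ grows. The arithmetic form
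of \cite[Question 1.1]{NP} therefore needs another method, and it has a natural
converse.

\begin{question}\label{q:main}
Which representations of inertia occur in the cohomology of $X_n$? Is there one
formula for the whole tower? How much of $X$ can be recovered from them?
\end{question}

We give such a formula for almost all isotypic components of the cohomology.
We then show, for tori and for abelian varieties with potentially good
reduction, that the wild characters in the formula recover $X$ itself.

\subsection{Main Results}
Let $C$ be the completion of $\Kb$, and let $T$ be the $p$-adic Tate module of
$G$. Set
$$\Lambda:=\Hom(T,\Z_p(1)),\qquad \Lambda^\times:=\Lambda\setminus p\Lambda,
\qquad \omega:=(\Lie G)^\vee .$$
We identify $\omega$ with the space of invariant $1$-forms. The
\emph{Hodge--Tate map} $h:\Lambda\to\omega\otimes_K C$ is recalled in Lemma
\ref{lem:HT}. For $G=\Gm^r$ it is $h(a)=\sum a_i\,dx_i/x_i$. Fix a prime
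$\ell\neq p$, an embedding $\iota:\mu_{p^\infty}(\Kb)\to\Ql^\times$, and a
primitive $p$-th root of unity $\zeta$.

\begin{dfn}\label{dfn:main}
\begin{enumerate}
\item For $a\in\Lambda^\times$ and $n\geq1$, let
$\chi=\chi_{a,n}:=\iota\circ(a\bmod p^n)$. Every character of $T$ of order
$p^n$ has this form. Let $K_\chi$ be the smallest extension of $K(\mu_{p^n})$
whose Galois group fixes $a\bmod p^n$.
\item The cover $[p^n]$ and the character $\chi$ define a rank one sheaf
$\s{L}_\chi$ on $G$ over $K_\chi$. For $L\supset K_\chi$, its stalk at
$z\in G(L)$ is the \emph{Kummer character}
$\chi_z(\sigma)=\chi(\sigma z_n-z_n)$ of $\Gal_L$, where $p^nz_n=z$. For a
lisse $\Ql$-sheaf $\s{F}$ on $X$, set
$$V_\chi(X,\s{F}):=\HH^d(X_{\Kb},\s{F}\otimes\s{L}_\chi),\qquad
V_\chi(X):=V_\chi(X,\Ql).$$
\item Let $\xi\in\omega\otimes L$, and let $z$ be a zero of $\xi|_X$. Let $Q_z$
be the quadratic term at $z$ of a local primitive of $\xi|_X$. If $Q_z$ is
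nondegenerate, let $\varepsilon_z$ be the quadratic character of $\Gal_{L(z)}$
attached to $\tau_n^d\det(Q_z)$, where $\tau_n:=p^{n-1}(\zeta-1)^p$.
\item Let $\gauss$ be the unramified character
$\HH^1_c(\A^1_{\overline{\mathbb F}_p},\s{A})$. Here $\s{A}$ is the rank one
sheaf attached by $\iota$ to the torsor $y^p-y=v^2$, on which $\zeta$ acts by
$y\mapsto y+1$. Frobenius acts on $\gauss$ by a quadratic Gauss sum, up to
sign.
\end{enumerate}
\end{dfn}

The group $\HH^d(X_{n,\Kb},\Ql)$ is the sum of the $V_\chi(X)$ over the
characters of order dividing $p^n$. These are the finite order counterparts of
the generalized Alexander modules of \cite{NP}. Our first result computes them.

\begin{thm}\label{thm:A}
Let $\s{F}$ be a lisse $\Ql$-sheaf on $X$. There is an open subset
$\Omega\subset\Lambda^\times$, with complement of Haar measure zero, having the
following property. For every compact $\Omega_0\subset\Omega$ there is an
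integer $n_0$ such that, for $a\in\Omega_0$, $n\geq n_0$ and $\chi=\chi_{a,n}$:
\begin{enumerate}
\item There is a form $\xi\in\omega\otimes K_\chi$ with
$|\xi-h(a)|\leq|p|^{2n/3}$.
\item Let $L\supset K_\chi$ be a closed subfield of $C$, and let
$\xi\in\omega\otimes L$ satisfy the inequality in (1). Then $\xi|_X$ has
finitely many zeros, all nondegenerate, and
$$
V_\chi(X,\s{F})\;\cong\;\bigoplus_{z}\Ind_{\Gal_{L(z)}}^{\Gal_L}
\bigl(\s{F}_z\otimes\chi_z\otimes\varepsilon_z\otimes\gauss^{\otimes d}\bigr).
$$
The sum is over the closed points $z\in X_L$ at which $\xi|_X$ vanishes.
\item $\HH^i(X_{\Kb},\s{F}\otimes\s{L}_\chi)=0$ for $i\neq d$.
\end{enumerate}
\end{thm}

\begin{ex}
Let $X=\{x+y=1\}\subset\Gm^2$ and $a=(a_1,a_2)\in\Z^2$. The only zero of $h(a)$
is $x=a_1/(a_1+a_2)$, and $\chi_z$ is the Kummer character of
$a_1^{a_1}a_2^{a_2}/(a_1+a_2)^{a_1+a_2}$. This is the character found by
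Coleman and McCallum \cite{CM} in the local component at $p$ of a Jacobi sum
Hecke character.
\end{ex}

The converse needs some terminology. The \emph{upper density} of a set of
characters of $T$ is the upper limit, as $n\to\infty$, of its proportion among
the characters of order $p^n$. \emph{Density} is defined in the same way. The
\emph{stabilizer} of $X$ is the group of $g\in G(\Kb)$ with $g+X=X$. We put
$V:=T\otimes\Q_p$ and consider the following hypothesis on $G$:
\begin{center}
(V)\quad For every finite $K'/K$, the image $\Gamma'$ of $\Gal_{K'}$ in
$\GL(V)$\\ satisfies $\HH^0(\Gamma',V)=\HH^1(\Gamma',V)=0$.
\end{center}
It holds for tori, since $\Gamma'$ then contains a scalar different from $1$.
It holds for abelian varieties with potentially good reduction, by the
vanishing theorem of Coates, Sujatha and Wintenberger \cite{CSW}.

Let $X'\subset G'$ be a second pair over $K$, and let $\phi:T\to T'$ be an
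isomorphism of Galois modules. The Hodge--Tate decomposition attaches to $\phi$
a $K$-linear isomorphism $d\phi:\Lie G\to\Lie G'$. Over a local field, $d\phi$
need not come from any algebraic map. We write $\chi':=\chi\circ\phi^{-1}$.

\begin{thm}\label{thm:B}
Suppose that $G$ satisfies {\rm(V)}, and that $X$ and $X'$ have trivial
stabilizers. Let $c:\Gal_K\to T'$ be a continuous cocycle. Suppose that, for a
set of $\chi$ of positive upper density, the representations
$$V_\chi(X)\quad\text{and}\quad V_{\chi'}(X')\otimes(\chi'\circ c)$$
of the wild inertia group of $K_\chi$ have a common irreducible constituent.
Then there is a unique isomorphism $X\to X'$ over $K$ whose differential at
every point is the restriction of $d\phi$.
\end{thm}

Thus non-isomorphic varieties have disjoint wild local monodromy for almost all
$\chi$. The cocycle $c$ accounts for the choice of origin. The proof rests on a
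finiteness theorem in $p$-adic Hodge theory. Let
$\B:=(\Bcris^+)^{\varphi=p}$.

\begin{thm}\label{thm:C}
Let $\rho$ be a de Rham representation of $\Gal_K$, with kernel $H$ and image
$\Gamma$. Suppose that $F:=C^H$ contains $\mu_{p^\infty}$. Then the following
$\Q_p$-vector spaces are finite dimensional:
\begin{enumerate}
\item the space of $\Gamma$-locally analytic vectors in $\B^H$;
\item the space of $\Gamma$-locally analytic $z\in F$ such that, for some
$k\geq0$, the element $\exp(p^kz)$ has all its $p$-power roots in $F$.
\end{enumerate}
\end{thm}

\begin{rmk}
We do not treat $p=2$, or the characters outside the range of Theorem
\ref{thm:A}. Hypothesis (V) is used only in Step 4 of Section \ref{sec:B}, and
Theorem \ref{thm:B} makes no claim when it fails.
\end{rmk}

\subsection{Applications}

\subsubsection{Reduction of abelian covers}
For a set of $\chi$ of density one, $V_\chi(X)$ is potentially unramified,
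supersingular and independent of $\ell$, however bad the reduction of $X$ is.
If the Galois action on $T$ is large, only finitely many $\chi$ are exceptional.
See Corollary \ref{cor:reduction}.

\subsubsection{Anabelian geometry}
Let $X$ be a subvariety with trivial stabilizer of its generalized Albanese
variety $G$, and suppose that $G$ satisfies (V). Among such varieties, $X$ is
determined by its \'etale homotopy type over $K$. See Corollary
\ref{cor:anabelian}. This applies to smooth ample divisors with trivial
stabilizer in abelian varieties of dimension at least $3$ with good reduction,
although their geometric fundamental groups are abelian.

\subsection{Historical/Related work}
Theorem \ref{thm:A} is a mixed characteristic analog of Laumon's principle of
stationary phase \cite{Laumon}. The closest earlier results that we know concern
curves. Coleman and McCallum \cite{CM} treat the covers of $\mathbb P^1$
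branched at three points. Lepage \cite{Lepage} showed that a zero of the
Hodge--Tate differential of a $\Z_p(1)$-torsor on a curve produces
Artin--Schreier components in the reduction of the covers. Our local computation
extends his to higher dimension. The way we embed the cohomology of an affinoid
in global cohomology is standard in the study of the Lubin--Tate tower (see
\cite{Mieda}). The additional point here is that, by the index theorem of
Franecki and Kapranov \cite{FK}, these pieces exhaust the cohomology.

Over $p$-adic fields, Mochizuki \cite{Mochizuki} proved that hyperbolic curves
are anabelian. For iterated fibrations in curves, see \cite{Carlson}. Schmidt
and Stix \cite{SS} showed that smooth subvarieties of products of hyperbolic
curves over finitely generated fields of characteristic zero are determined by
their homotopy types. They start from Mochizuki's theorem and then argue over
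finite fields, and they note that they could not extend this to sub-$p$-adic
fields. Corollary \ref{cor:anabelian} concerns a different class of varieties,
over a local field, and does not use Mochizuki's theorem. Curves over finite
fields are recovered from abelian data in \cite{BKT,BV}.

Theorem \ref{thm:C} uses the theory of locally analytic vectors of Berger and
Colmez \cite{BC}. For such vectors in period rings and on the Fargues--Fontaine
curve, see \cite{GPP,Porat,Poyeton}. Our proof imitates Hartshorne's finiteness
argument for formal functions along a subvariety with ample normal bundle
\cite{Hartshorne}.

\subsection{Contents}
Section \ref{sec:prelim} describes the sheaves $\s{L}_\chi$ near the origin,
defines $\Omega$, and computes a local model. Section \ref{sec:A} proves Theorem
\ref{thm:A}. Section \ref{sec:B} proves Theorem \ref{thm:B} assuming Theorem
\ref{thm:C}, which is proved independently in Section \ref{sec:C}. The
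applications are in Section \ref{sec:app}.\\

{\bf Notation:} $\Gal_L$ is the absolute Galois group of $L$, and $e(X)$ is the
Euler characteristic of $X_{\Kb}$. Norms on $\Lie G$ and $\omega$ are sup norms
for a fixed $K$-basis. Tangent spaces of $G$ are identified with $\Lie G$ by
translation. Homomorphisms and cohomology of profinite groups are continuous.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Hodge--Tate Map}
For small $r\in|K^\times|$, the logarithm identifies an open affinoid subgroup
$N(r)\subset G^{\rm an}$ with the polydisk of radius $r$ in $\Lie G$. For
$a\in\Lambda$, let $\s{P}_{a,n}$ be the $\mu_{p^n}$-torsor on $G_C$ obtained by
pushing out $[p^n]$ along $a\bmod p^n$. It is multiplicative, and it is pointed
at the origin. The following description goes back to Tate and Coleman (see
\cite{Coleman}). We include a proof of the form that we need.

\begin{lem}\label{lem:HT}
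For a suitable $N=N(r)$, there is a unique $\Z_p$-linear map
$h:\Lambda\to\omega\otimes C$ such that $|\pair{h(a)}{\log}|\leq|p|$ on $N$, and
such that $\s{P}_{a,n}|_{N_C}$ is the torsor of $p^n$-th roots of
$\exp\pair{h(a)}{\log}$ for all $a$ and $n$. Moreover:
\begin{enumerate}
\item $h$ is Galois equivariant, and its image spans $\omega\otimes C$.
\item For $K'/K$ finite, the map $v\mapsto\pair{h(\cdot)}{v}$ identifies
$\Lie G\otimes K'$ with $\Hom_{\Gal_{K'}}(\Lambda,C)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $N_0=N(r_0)$ and $N=N(|p|r_0)$. Let $\s{U}$ be the group of units on
$N_{0,C}$ with value $1$ at the origin. Any $f\in\s{U}$ satisfies $|f-1|<1$ on
$N_0$, and hence $|\log f|\leq|p|$ on $N$. Since $N_{0,C}$ has trivial Picard
group, $\s{P}_{a,n}$ is given there by some $f_n\in\s{U}$, unique modulo
$\s{U}^{p^n}$. We have $f_{n+1}/f_n\in\s{U}^{p^n}$. So the $\log f_n$ converge
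on $N$ to a function $g$ with $|g-\log f_n|\leq|p|^{n+1}$, and $\exp(g)/f_n$ is
a $p^n$-th power on $N$.

By multiplicativity, $f_n(x+y)/f_n(x)f_n(y)$ is a $p^n$-th power on
$N_0\times N_0$. Hence $g$ is additive, that is, a linear form in $\log$. This
defines $h(a)$. The same estimate shows that a linear form vanishes if its
exponential is a $p^n$-th power for all $n$. This gives uniqueness, linearity
and equivariance.

Suppose that $v\neq0$ is killed by every $h(a)$. Then all the covers $[p^n]$
split over a fixed small disk $s\mapsto\exp(sv)$. Let $\psi_n$ be the lift of
this disk along $[p^n]$ with $\psi_n(0)=0$. The maps $s\mapsto\psi_n(p^ns)$ glue
to a nonconstant analytic map $\A^1_C\to G_C$. There is no such map to an
abelian variety \cite{Cherry} or to a torus, and hence none to $G$. This proves
(1). The map in (2) is injective by (1). By the Hodge--Tate decomposition of
$T$, both sides have dimension $\dim G$.
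\end{proof}

Part (2) defines $d\phi$, and shows that $h$ is compatible with $\phi$.

Let $F\subset C$ be a closed subfield containing $K(\mu_{p^\infty})$. Let
$$\delta:F\to\Hom(\Gal_F,\Q_p(1))$$
be the $\Q_p$-linear map which sends $z\in p\s{O}_F$ to the Kummer class of
$\exp z$. For each $\sigma$, the map $z\mapsto\delta(z)(\sigma)$ is bounded on
$p\s{O}_F$, and is therefore continuous. If $\Gal_F$ acts trivially on $T$, we
also have the Kummer homomorphism $\kappa:G(F)\to\Hom(\Gal_F,T)$. An isomorphism
of pointed torsors on a connected space is unique, so the isomorphisms of Lemma
\ref{lem:HT} descend to $F$. Therefore
\begin{equation}\label{eq:kummer}
a\circ\kappa(y)=\delta\pair{h(a)}{\log y}\qquad(a\in\Lambda,\ y\in N(F)).
\end{equation}

\subsection{Generic Directions}\label{sec:generic}
Let $T_X^*G\subset X\times\omega$ be the conormal bundle. The fiber of the Gauss
map $T_X^*G\to\omega$ over $\xi$ is the zero scheme of $\xi|_X$. Let
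$\omega^\circ\subset\omega$ be the largest open set over which this map is
finite \'etale. It is a dense open cone defined over $K$. For
$\xi\in\omega^\circ$, all zeros of $\xi|_X$ are nondegenerate. We identify $\Kb$
and $\Ql$ with $\mathbb C$ in order to use three known results.
\begin{enumerate}
\item Over $\omega^\circ$, the Gauss map has degree $\nu:=(-1)^de(X)$
\cite{FK}.
\item There is a proper Zariski closed subset $\Sigma$ of the torus of
characters of $\HH_1(G(\mathbb C),\Z)$ such that
$\HH^i(X_{\Kb},\s{F}\otimes\s{L}_\chi)=0$ for $i\neq d$ and $\chi\notin\Sigma$.
This is generic vanishing for the perverse sheaf $\s{F}[d]$ on $G$
\cite{Kramer,LMW}.
\item The torsion points of $\Sigma$ lie in finitely many torsion translates of
proper subtori \cite{Laurent}. Hence there are nonzero
$t_1,\dots,t_s\in\HH_1(G(\mathbb C),\Z)\subset T$ such that each torsion
character in $\Sigma$ is trivial on some $t_j$.
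\end{enumerate}

\begin{dfn}\label{dfn:Omega}
Let $\Omega$ be the set of $a\in\Lambda^\times$ such that
$h(a)\in\omega^\circ(C)$, and such that
$\HH^i(X_{\Kb},\s{F}\otimes\s{L}_{\chi_{b,n}})=0$ for $i\neq d$, for all $b$ in
some neighborhood of $a$ and all $n$ beyond some bound.
\end{dfn}

The set $\Omega$ is open. By (2) and (3), it contains every $a$ with
$h(a)\in\omega^\circ(C)$ and $a(t_j)\neq0$ for all $j$. By Lemma
\ref{lem:HT}(1), its complement lies in the zero set of a nonzero polynomial, and
so has measure zero. By transport of structure, $\Omega$ is stable under
$a\mapsto a\circ\sigma^{-1}$ for $\sigma\in\Gal_K$.

\subsection{The Local Model}
We use the \'etale cohomology of adic spaces \cite{Huber}. For a variety over
$C$ it agrees with algebraic cohomology, with or without compact supports. For a
lisse sheaf of $\ell$-power torsion on a smooth affine formal scheme over
$\s{O}_C$, both kinds of cohomology of the generic fiber agree with those of the
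special fiber, compatibly with the map forgetting supports. See \cite[\S\S3.5,
3.8, 5.7]{Huber}. All groups below are finite for finite coefficients, and we
pass to the limit without comment.

\begin{lem}\label{lem:gauss}
Let $L\supset K(\mu_{p^n})$ be a closed subfield of $C$, and let
$Q=\sum_{i=1}^d q_iu_i^2$ with $q_i\in L^\times$. Let $D$ be the polydisk
$\{|q_iu_i^2|\leq|\tau_n|\text{ for all }i\}$. Let $\s{K}$ be the rank one sheaf
on $D$ attached by $\iota$ to the $p^n$-th roots of $\exp Q$. Then
$$\HH^d_c(D_C,\s{K})\to\HH^d(D_C,\s{K})$$
is an isomorphism of lines. The group $\Gal_L$ acts on them by
$\varepsilon\otimes\gauss^{\otimes d}$, where $\varepsilon$ is the quadratic
character of $\tau_n^d\prod q_i$.
\end{lem}

\begin{proof}
Put $\lambda=\zeta-1$ and $v_i=u_i\sqrt{q_i/\tau_n}$. Then $D_C$ is the unit
polydisk in the $v_i$, and $Q/p^{n-1}=\lambda^p\sum v_i^2$. The torsor is
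induced from the $\mu_p$-torsor $w^p=\exp(Q/p^{n-1})$. Substitute
$w=1+\lambda y$ and divide by $\lambda^p$. Since $p/\lambda^{p-1}\equiv-1$, we
get a monic equation with integral coefficients whose reduction is
$y^p-y=\sum v_i^2$.

Thus $\s{K}$ extends to the formal polydisk, with reduction
$\s{A}^{\boxtimes d}$. The cohomology of $\s{A}$ is a line in degree one, on
which forgetting supports is an isomorphism \cite{Deligne}. The K\"unneth
formula gives the first claim. The involution $v\mapsto-v$ acts on this line by
$-1$, because the Artin--Schreier sheaf on the quotient line has no cohomology.
Finally, $\Gal_L$ fixes the coordinate $y$, and it multiplies $v_i$ by the
quadratic character of $q_i/\tau_n$.
\end{proof}

\section{Proof of Theorem \ref{thm:A}: stationary phase}\label{sec:A}

We take $\Omega$ as in Definition \ref{dfn:Omega}. By compactness, it is enough
to treat all $a$ in a small neighborhood of a given $a_0\in\Omega$. Part (3)
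then holds by definition. Implied constants below do not depend on $a$, $n$,
$\xi$ or $L$.

For $\sigma\in\Gal_{K_\chi}$ we have $\sigma h(a)-h(a)\in p^nh(\Lambda)$. By
Ax's approximation theorem \cite{Ax}, $h(a)$ is within $O(|p|^n)$ of
$\omega\otimes K_\chi$. This proves (1). We now prove (2).\\

{\bf Step 1:} \emph{Coordinates at the zeros.} Let $\xi_0=h(a_0)$. The Gauss map
is finite \'etale over $\xi_0$. So every $\xi$ near $\xi_0$ has exactly $\nu$
zeros $z_j(\xi)\in X(C)$, which are nondegenerate and depend analytically on
$\xi$. Choose $K$-linear maps $\pi_j:\Lie G\to K^d$ which are injective on the
tangent space of $X$ at $z_j(\xi_0)$. By the inverse function theorem with
parameters, there are $r,M>0$ such that, for $\xi$ near $\xi_0$ and
$z=z_j(\xi)$:
\begin{enumerate}
\item[(a)] The map $u=\pi_j\log(x-z)$ identifies a neighborhood
$B_z\subset z+N$ of $z$ in $X$ with the polydisk of radius $r$. On $B_z$ the
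function $\log(x-z)$ is a power series in $u$ over $L(z)$, of norm at most
$M|u|$.
\item[(b)] We have $|\pair{\xi}{\log(x-z)}-Q_z(u)|\leq M|u|^3$ on $B_z$. The
entries of the matrix of $Q_z$, and of its inverse, have norm at most $M$.
\end{enumerate}
After decreasing $r$, we may also assume:
\begin{enumerate}
\item[(c)] $\s{F}$ is constant on $B_{z,C}$.
\end{enumerate}
Indeed, a finite \'etale cover which trivializes a lattice of $\s{F}$ modulo
$\ell$ splits near $z_j(\xi_0)$. The remaining monodromy is pro-$\ell$, and a
closed polydisk over $C$ has no connected Galois cover of degree $\ell$.\\

{\bf Step 2:} \emph{Reduction to the local model.} Since $p$ is odd, a change of
variables in $\GL_d(\s{O}_{L(z)})$ gives $Q_z=\sum q_iu_i^2$ with
$M^{-1}\leq|q_i|\leq M$. Let $D_z=\{|q_iu_i^2|\leq|\tau_n|\text{ for all }i\}$.
Note that $|\tau_n|=|p|^{n+1/(p-1)}$. On $D_z$ we have $|u|=O(|p|^{n/2})$, so
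$D_z\subset B_z$ for large $n$. By (a) and (b), the function
$$E:=\pair{h(a)}{\log(x-z)}-Q_z(u)$$
satisfies
$$|E|\leq M\max\bigl(|h(a)-\xi|\,|u|,\ |u|^3\bigr)=O(|p|^{7n/6})$$
on $D_z$. For large $n$ this is smaller than $|\tau_n|$. Then $\exp(E/p^n)$
converges, so $\exp E$ is a $p^n$-th power.

By Lemma \ref{lem:HT} and multiplicativity, $\s{L}_\chi\otimes\chi_z^{-1}$ is
isomorphic on $D_{z,C}$ to the sheaf $\s{K}$ of Lemma \ref{lem:gauss}. Both
sheaves are defined over $L(z)$ and trivialized at $z$, so they are isomorphic
over $L(z)$. By (c) and Lemma \ref{lem:gauss},
\begin{equation}\label{eq:local}
\HH^d_c(D_{z,C},\s{F}\otimes\s{L}_\chi)\xrightarrow{\ \sim\ }
\HH^d(D_{z,C},\s{F}\otimes\s{L}_\chi)\cong
\s{F}_z\otimes\chi_z\otimes\varepsilon_z\otimes\gauss^{\otimes d}.
\end{equation}

{\bf Step 3:} \emph{A dimension count.} Choose one zero $z$ in each
$\Gal_L$-orbit. Let $D\subset X_C$ be the union of the conjugates of the
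corresponding $D_{z,C}$. These are $\nu$ polydisks of radius $O(|p|^{n/2})$
whose centers stay a fixed distance apart. So they are disjoint for large $n$.
With coefficients in $\s{F}\otimes\s{L}_\chi$, we have equivariant maps
$$\HH^d_c(D)\to\HH^d_c(X_C)\to\HH^d(X_C)\to\HH^d(D).$$
The composite is an isomorphism by \eqref{eq:local}. Hence the last map is
surjective, and its target has dimension $\nu\cdot\mathrm{rk}\,\s{F}$. By (3),
the dimension of its source is $(-1)^de(X)\cdot\mathrm{rk}\,\s{F}$, which is the
same number. Thus $V_\chi(X,\s{F})\cong\HH^d(D)$. By \eqref{eq:local}, this is
the stated sum of induced representations. \qed

\section{Proof of Theorem \ref{thm:B}: recovering $X$}\label{sec:B}

In this section we assume Theorem \ref{thm:C}. We use $\phi$ and $d\phi$ to
identify the Tate modules and the Lie algebras of $G$ and $G'$. The maps $h$ for
$G$ and $G'$ then agree.

Two isomorphisms $X_C\to X'_C$ with differential $d\phi$ differ by an
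automorphism $f$ of $X_C$ such that $f(x)-x$ has zero differential. Such an $f$
is a translation, and hence is the identity. This proves uniqueness. By descent
along $\Aut(C/K)$, it is therefore enough to construct the isomorphism over $C$.
In particular we may enlarge $K$, which preserves the hypotheses.\\

{\bf Step 0:} \emph{Choice of a field.} Let $\Omega$ and $\Omega'$ be the sets
given by Theorem \ref{thm:A} for the constant sheaves on $X$ and $X'$. Let
$\s{S}$ be the set of $a\in\Lambda^\times$ such that $\chi_{a,n}$ lies in the
given set of characters for infinitely many $n$. It has positive measure. Choose
$a_0\in\Omega\cap\Omega'$ such that every neighborhood of $a_0$ meets $\s{S}$ in
a set of positive measure.

Let $\eta$ be the unramified character which sends Frobenius to $1+p$. Put
$\rho=V\oplus\Q_p(1)\oplus\eta$, a de Rham representation, and let $H$, $\Gamma$
and $F$ be as in Theorem \ref{thm:C}. Then $h(\Lambda)\subset\omega\otimes F$. By
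Krasner's lemma, after enlarging $K$ we may assume that the zeros of $h(a_0)$ on
$X$ and on $X'$ are $F$-rational. We record two properties.
\begin{enumerate}
\item[(i)] A homomorphism $H\to\Z_p$ which vanishes on the wild inertia subgroup
of $H$ is zero. Indeed, since $\eta$ is trivial on $H$, the quotient of $H$ by
this subgroup has order prime to $p$.
\item[(ii)] $\HH^1(\Gamma_1,V)=0$ for every open subgroup
$\Gamma_1\subset\Gamma$. Indeed, the kernel $\Delta$ of $\Gamma_1\to\GL(V)$ is
central. So $\HH^1(\Delta,V)^{\Gamma_1}=\Hom(\Delta,V^{\Gamma_1})=0$, and the
claim follows from (V) by inflation and restriction.
\end{enumerate}

{\bf Step 1:} \emph{Matching the zeros.} Let $U\subset\Omega\cap\Omega'$ be a
small ball around $a_0$. For $a\in U$, the zeros of $h(a)$ are points
$x_i(a)\in X(F)$ and $x'_j(a)\in X'(F)$. We take $U$ so small that
$x_i(a)-x_i(a_0)\in N(F)$, and that its logarithm is a convergent power series
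on $U$. We do the same for the $x'_j$.

Apply Theorem \ref{thm:A} with $L=F$ and $\xi=h(a)$. The characters
$\varepsilon_z$ and $\gauss$ are trivial on wild inertia. So for
$a\in\s{S}\cap U$ there is a pair $(i,j)$ such that
\begin{equation}\label{eq:match}
a\circ\bigl(\kappa(x_i(a))-\kappa(x'_j(a))-c\bigr)\in\Hom(H,\Z_p(1))
\end{equation}
vanishes modulo $p^n$ on wild inertia for infinitely many $n$. By (i), it is
zero. One pair $(i,j)$ works for a set of $a$ of positive measure. Write $x=x_i$
and $x'=x'_j$, and set
\begin{align*}
Y(a)&:=\log(x(a)-x(a_0))-\log(x'(a)-x'(a_0))\in\Lie G\otimes F,\\
c_0&:=\kappa(x(a_0))-\kappa(x'(a_0))-c\in\Hom(H,T).
\end{align*}
By \eqref{eq:kummer}, the expression \eqref{eq:match} equals
$\delta\pair{h(a)}{Y(a)}+a\circ c_0$. Its value at any $\sigma\in H$ is a
convergent power series on $U$ which vanishes on a set of positive measure.
Hence
\begin{equation}\label{eq:critical}
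\delta\pair{h(a)}{Y(a)}+a\circ c_0=0\qquad\text{for all }a\in U.
\end{equation}

{\bf Step 2:} \emph{Differentiating the critical value.} Let $b\in\Lambda$. The
vector $\partial_bY(a)$ is the difference of a tangent vector to $X$ at $x(a)$
and a tangent vector to $X'$ at $x'(a)$. Both are killed by $h(a)$. So the
derivative of \eqref{eq:critical} in the direction $b$ is
$$\delta\pair{h(b)}{Y(a)}+b\circ c_0=0.$$
Since $Y(a_0)=0$, we get $c_0=0$. Therefore
\begin{equation}\label{eq:kernel}
y(a)(b):=\pair{h(b)}{Y(a)}\in\ker\delta\qquad(a\in U,\ b\in\Lambda).
\end{equation}
The kernel of $\delta$ is infinite dimensional, because $F$ is perfectoid. The
next three steps show that $Y=0$ nevertheless.\\

{\bf Step 3:} \emph{Finiteness.} Fix $a\in U$. For $\gamma\in\Gamma$ near $1$,
the point $\gamma x(a)$ is a zero of $h(\gamma a)$ close to $x(a)$. So it equals
$x(\gamma a)$. The same holds for $x'$, and hence
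$\gamma Y(a)=Y(\gamma a)-Y(\gamma a_0)$. In $\Hom(\Lambda,F)$ this reads
\begin{equation}\label{eq:equiv}
\gamma\cdot y(a)=y(\gamma a)-y(\gamma a_0).
\end{equation}
In particular, each $y(a)(b)$ is a locally analytic vector. Let $W$ be the space
of locally analytic vectors in $\ker\delta$. It is finite dimensional by Theorem
\ref{thm:C}(2). By \eqref{eq:kernel}, $y$ is an analytic map from $U$ to the
finite dimensional representation $\Hom(\Lambda,W)$ of $\Gamma$.\\

{\bf Step 4:} \emph{The space $\Hom(\Lambda,W)$ has no nonzero vector killed by
$\Lie\Gamma$.} Such a vector $\psi$ is fixed by an open subgroup
$\Gamma_1\subset\Gamma$, with fixed field $K'$ say. By Lemma \ref{lem:HT}(2), we
have $\psi=\pair{h(\cdot)}{v}$ with $v\in\Lie G\otimes K'$. After scaling,
$v=\log g$ with $g\in N(K')$.

Since $\delta\circ\psi=0$, equation \eqref{eq:kummer} shows that the Kummer class
of $g$ in $\HH^1(K',V)$ vanishes on $H$. By (ii), this class is zero. So a
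nonzero multiple of $g$ lies in $\bigcap_np^nG(K')$. This intersection is a
torsion group, because $G(K')$ is an extension of a finitely generated abelian
group by a finitely generated $\Z_p$-module. Hence $v=0$.\\

{\bf Step 5:} \emph{The function $Y$ is algebraic, and therefore zero.} Let
$\mathscr A\subset C[[a-a_0]]$ be the ring of series which are algebraic over
the field of rational functions. The zeros of $\xi$ are algebraic functions of
$\xi$, the differential of $\log$ is algebraic, and $h$ is linear. So the
partial derivatives of $Y$ have coordinates in $\mathscr A$.

Let $w_1,\dots,w_k$ be a $\Q_p$-basis of $W$. For fixed $b$, write
$y(a)(b)=\sum f_i(a)w_i$ with $f_i\in\Q_p[[a-a_0]]$. For each partial derivative
$\partial$, we have $\sum w_i\,\partial f_i\in\mathscr A$. The group of all field
automorphisms of $C$ over $\Q_p$ acts on coefficients and preserves
$\mathscr A$. Its fixed field is $\Q_p$, so the conjugates of $(w_1,\dots,w_k)$
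span $C^k$. Hence each $\partial f_i$ lies in $\mathscr A$.

Now differentiate \eqref{eq:equiv} along $Z\in\Lie\Gamma$. This gives
$$Z\cdot y(a)=(\partial_{Za}y)(a)-(\partial_{Za_0}y)(a_0)
\in\Hom(\Lambda,W)\otimes_{\Q_p}\mathscr A .$$
By Step 4, the coordinates of $y$ are linear combinations of those of the
$Z\cdot y$. So they lie in $\mathscr A$. By Lemma \ref{lem:HT}(1), so do the
coordinates of $Y$.

Let $\s{V}$ be the connected component through $(x(a_0),x'(a_0),h(a_0))$ of the
variety
$$\{(x,x',\xi):\ \xi\in\omega^\circ\cap\omega'^\circ,\
\xi|_{T_xX}=0,\ \xi|_{T_{x'}X'}=0\}$$
over $C$. It is \'etale over $\omega$ and over both conormal bundles. So its
projections $x$ and $x'$ to $X_C$ and $X'_C$ are dominant. Let $\vartheta$ and
$\vartheta'$ be the Maurer--Cartan forms of $G$ and $G'$. Then $Y$ is the
composite of $h$ with a local primitive of the $\Lie G$-valued form
$$\beta:=x^*\vartheta-x'^*\vartheta' .$$
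Since $h\otimes C$ is surjective, this primitive is algebraic. It is therefore a
rational function on some smooth projective variety generically finite over
$\s{V}$. Invariant forms on semi-abelian varieties pull back to forms with at
most logarithmic poles. But the differential of a function has a non-logarithmic
pole along any polar divisor of that function. So the primitive is constant, and
$\beta=0$.\\

{\bf Step 6:} \emph{The isomorphism.} Let $\s{Z}\subset X_C\times X'_C$ be the
closure of the image of $\s{V}$. Let $G''\subset G_C\times G'_C$ be the connected
subgroup generated by $\s{Z}-\s{Z}$. For large $k$, the alternating sum map
$\s{Z}^{2k}\to G''$ is dominant. So an invariant form which vanishes on $\s{Z}$
vanishes on $G''$. Since $\beta=0$, it follows that $\Lie G''$ lies in the graph
of $d\phi$. Hence both projections of $G''$ have finite kernel.

The coset of $G''$ containing $\s{Z}$ is thus a finite \'etale Galois cover of a
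coset in $G_C$. Since $\s{Z}$ dominates $X_C$, it is a connected component of the
preimage of $X_C$. So $\s{Z}\to X_C$ is a Galois cover, whose group consists of
the elements $(0,g')\in G''$ stabilizing $\s{Z}$. Such a $g'$ stabilizes $X'$,
and so is zero. Therefore $\s{Z}\to X_C$ is an isomorphism. By symmetry, so is
$\s{Z}\to X'_C$. Thus $\s{Z}$ is the graph of an isomorphism with differential
$d\phi$. \qed

\section{Proof of Theorem \ref{thm:C}: locally analytic vectors}\label{sec:C}

We use the following facts from \cite{FF,Fontaine}.
\begin{enumerate}
\item[(a)] $\B$ is a Banach space, and its maps to the $\BdR^+/t^k$ are
continuous. It is identified with the space of compatible systems $(u_n)$ of
$p$-power roots in $1+\mathfrak m_C$. The map $\theta:\B\to C$ sends $(u_n)$ to
$\log u_0$, and has kernel $\Q_pt$.
\item[(b)] The Fargues--Fontaine curve of $C$ has a point $\infty$ with
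completed local ring $\BdR^+$. We have $\HH^0(\s{O})=\Q_p$ and
$\HH^0(\s{O}(1))=\B$. The expansion of sections of $\s{O}(1)$ at $\infty$ is the
inclusion $\B\subset\BdR^+$.
\item[(c)] Every vector bundle on the curve is a sum of stable bundles
$\s{O}(\lambda)$ with $\lambda\in\Q$. Slopes add under tensor products.
\end{enumerate}

\subsection{The Sen Operator}
Let $\mathfrak i\subset\Lie\Gamma$ be the Lie algebra of the image of inertia,
and let $m:=\dim\mathfrak i\geq1$. Let $\Theta\in\End(\rho)\otimes C$ be the Sen
operator of $\rho$. We use two theorems about it.
\begin{enumerate}
\item[(d)] $\mathfrak i$ is the smallest $\Q_p$-subspace of $\End(\rho)$ whose
$C$-span contains $\Theta$ \cite[\S3.2]{Sen}.
\item[(e)] Write $\Theta=\sum c_iZ_i$ with $Z_i\in\mathfrak i$. Then
$\sum c_iZ_i(z)=0$ for every locally analytic $z\in F$ \cite[Th\'eor\`eme
1.9 and \S6]{BC}.
\end{enumerate}
Let $R\subset(\BdR^+)^H$ be the ring of elements which are locally analytic
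modulo every power of $t$. The Lie algebra $\mathfrak i$ acts on $R$ by
derivations. Multiplication by $t$ is a closed embedding
$\BdR^+/t^k\to\BdR^+/t^{k+1}$, equivariant up to the cyclotomic character.
Hence $R\cap t\BdR^+=tR$.

\begin{lem}\label{lem:lift}
The operator $\Theta$ has a lift $\widetilde\Theta\in\mathfrak i\otimes R$. The
derivation $\mathfrak d:=t^{-1}\widetilde\Theta$ maps $R$ to $R$.
\end{lem}

\begin{proof}
Split the Hodge filtration of $D_{\rm dR}(\rho)$, and consider the operator
which is $-i$ on the $i$-th piece. By the de Rham comparison, it defines a Galois
invariant element of $\End(\rho)\otimes\BdR^+$ which lifts $\Theta$. Its entries
are fixed by $H$ and span a finite dimensional representation of $\Gamma$. So
they lie in $R$. Applying a linear projection $\End(\rho)\to\mathfrak i$ gives
$\widetilde\Theta$. By (e), we have
$\widetilde\Theta(R)\subset R\cap t\BdR^+=tR$.
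\end{proof}

Let $\s{T}\supset\mathfrak i\otimes\s{O}$ be the vector bundle which equals
$\mathfrak i\otimes\s{O}$ away from $\infty$, and whose lattice at $\infty$ is
$\mathfrak i\otimes\BdR^++\BdR^+\cdot t^{-1}\widetilde\Theta$.

\begin{lem}\label{lem:slopes}
All slopes of $\Sym^j\s{T}$ are at least $j/m$.
\end{lem}

\begin{proof}
Each summand $\s{O}(\lambda)$ of $\s{T}$ receives a nonzero map from
$\mathfrak i\otimes\s{O}$, so $\lambda\geq0$. If $\lambda=0$, this map is a
nonzero linear form $l:\mathfrak i\to\Q_p$ with
$t^{-1}l(\widetilde\Theta)\in\BdR^+$. Then $l(\Theta)=0$, contrary to (d). So the
slopes of $\s{T}$ are positive, with denominators at most $m$. The lemma follows
from (c), since $\Sym^j\s{T}$ is a quotient of $\s{T}^{\otimes j}$.
\end{proof}

\subsection{The Degree Bound}
Let $W_0\subset\B^H$ be a space of locally analytic vectors of finite dimension
$r$. Note that $W_0\subset R$. We shall bound $r$ in terms of $m$. The bundle
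$\s{M}:=W_0^\vee\otimes\s{O}(1)$ has rank $r$ and degree $r$. Each element $D$ of
the enveloping algebra $U(\mathfrak i)$ defines a global section
$$s_D:=(w\mapsto Dw)\in\Hom(W_0,\B)=\HH^0(\s{M}).$$
Let $\s{M}_j\subset\s{M}$ be the saturation of the subsheaf generated by the
$s_D$ with $D$ of order at most $j$. Put $\s{M}_{-1}=0$.

\begin{lem}\label{lem:wronskian}
We have $\s{M}_j=\s{M}$ for large $j$.
\end{lem}

\begin{proof}
Let $w_1,\dots,w_r$ be a basis of $W_0$. If the lemma fails, there are
$b_i\in\BdR^+$, not all zero, with $\sum b_i\,Dw_i=0$ for all $D$. Taylor
expansion in $\B$ gives $\sum b_i\,\gamma(w_i)=0$ for all $\gamma$ in an open
subgroup $I$ of the inertia group. The $\BdR$-space of tuples $(b_i)$ with this
last property is stable under $I$. So a nonzero tuple of minimal support, scaled
to have an entry $1$, has entries in $\BdR^I$.

The field $\BdR^I$ is a finite extension of $K_0:=W(\overline{\mathbb F}_p)[1/p]$,
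and the map $\BdR^I\otimes_{K_0}\Bcris\to\BdR$ is injective \cite{Fontaine}.
Hence the $w_i$ are linearly dependent over $K_0$. Since $\varphi(w_i)=pw_i$, a
relation of minimal support, scaled in the same way, is fixed by $\varphi$. Its
coefficients then lie in $\Q_p$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The sections $s_D$ define a generically surjective map
$\Sym^j\mathfrak i\otimes\s{O}\to\s{M}_j/\s{M}_{j-1}$. We claim that it extends
to $\Sym^j\s{T}$. The lattice of $\Sym^j\s{T}$ at $\infty$ is spanned by the
products $Z_1\cdots Z_{j-k}(t^{-1}\widetilde\Theta)^k$ with $Z_i\in\mathfrak i$.
Such a product is the leading symbol of the operator
$$Z_1\circ\dots\circ Z_{j-k}\circ\mathfrak d^k=\sum_D b_DD,$$
where $b_D\in R[1/t]$ and each $D\in U(\mathfrak i)$ has order at most $j$. By
Lemma \ref{lem:lift}, this operator maps $W_0$ into $\BdR^+$. So $\sum b_Ds_D$
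has no pole at $\infty$. Since $\s{M}_j$ is saturated, this sum lies in the
completed stalk of $\s{M}_j$. This proves the claim.

Let $r_j$ be the rank of $\s{M}_j/\s{M}_{j-1}$. Then
$r_j\leq\binom{j+m-1}{j}$. By Lemma \ref{lem:slopes}, the degree of
$\s{M}_j/\s{M}_{j-1}$ is at least $r_jj/m$. By Lemma \ref{lem:wronskian},
$$\sum_jr_j=r=\deg\s{M}\geq\sum_jr_j\,j/m .$$
It follows that
$$\sum_{j\geq2m}r_j\leq\sum_{j\geq2m}r_j(j/m-1)\leq\sum_{j<m}r_j .$$
Hence $r\leq2\sum_{j<2m}\binom{j+m-1}{j}$. This proves (1).

For (2), we must consider the locally analytic vectors in the closed subspace
$\ker\delta\subset F$. By (a), there is an exact sequence of Banach
representations
$$0\to\Q_pt\to\B^H\xrightarrow{\ \theta\ }\ker\delta\to0.$$
It has a bounded linear section $s$. It is enough to show that $w\in\B^H$ is
locally analytic whenever $z=\theta(w)$ is.

Let $\gamma_1,\dots,\gamma_e$ be an ordered basis of a uniform open subgroup of
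$\Gamma$. Put
$\mathbf b^\alpha=(\gamma_1-1)^{\alpha_1}\cdots(\gamma_e-1)^{\alpha_e}$. By
Amice's criterion (see \cite[\S4]{ST}), a vector $v$ is locally analytic if and
only if $\|\mathbf b^\alpha v\|=O(q^{|\alpha|})$ for some $q<1$. Choose such a
$q\geq|p|$ for $z$, and write
$\mathbf b^\alpha w=s(\mathbf b^\alpha z)+\beta_\alpha t$. For $\alpha\neq0$ we
have $\mathbf b^\alpha=(\gamma_i-1)\mathbf b^{\alpha'}$ for some $i$ and some
$\alpha'$ with $|\alpha'|=|\alpha|-1$. Since $(\gamma_i-1)t\in p\Z_pt$, we get
$$|\beta_\alpha|\leq\max\bigl(|p|\,|\beta_{\alpha'}|,\ Mq^{|\alpha|}\bigr)$$
for a constant $M$. By induction, $|\beta_\alpha|=O(q^{|\alpha|})$. So $w$ is
locally analytic.
\end{proof}

\section{Reduction of Abelian Covers and Homotopy Types}\label{sec:app}

\subsection{Reduction of Abelian Covers}
We call a representation of a local Galois group \emph{supersingular of weight
$d$} if an open subgroup acts through an unramified scalar character whose
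square is $\Ql(-d)$.

\begin{cor}\label{cor:reduction}
\begin{enumerate}
\item For a set of $\chi$ of density one, $V_\chi(X)$ is supersingular of weight
$d$. For these $\chi$, the traces of the Weil group of $K_\chi$ lie in
$\Q(\mu_{p^\infty})$, embedded by $\iota$, and are independent of $\ell$.
\item If $e(X)\neq0$, the share of these summands in the total dimension of
$\HH^*(X_{n,\Kb},\Ql)$ tends to $1$.
\item If all orbits of $\Gal_K$ on $\Hom(T,\Z_p)\setminus\{0\}$ are open, then
(1) holds for all but finitely many $\chi$.
\end{enumerate}
\end{cor}

\begin{proof}
Compact subsets of $\Omega$ have relative measure arbitrarily close to $1$. In
Theorem \ref{thm:A}, the characters $\chi_z$ and $\varepsilon_z$ have finite
order, and $\gauss^{\otimes2}$ agrees with $\Ql(-1)$ on an open subgroup. The
formula involves $\ell$ only through $\iota$. This gives (1).

The Betti numbers of rank one local systems on $X$ are bounded, since
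$X(\mathbb C)$ has the homotopy type of a finite complex. This gives (2). In case
(3), every orbit meets the dense, Galois stable set $\Omega$. So
$\Omega=\Lambda^\times$, which is compact.
\end{proof}

\begin{ex}
Let $X$ be a curve of genus $g\geq2$ embedded in its Jacobian. Suppose that the
image of $\Gal_K$ in $\mathrm{GSp}_{2g}(\Q_p)$ is open. By (3) and the criterion
of N\'eron--Ogg--Shafarevich, there is an $n_0$ such that the Prym variety of
$X_n\to X_{n_0}$ has potentially good, supersingular reduction for every
$n>n_0$.
\end{ex}

\subsection{\'Etale Homotopy Types}
We now make the following hypothesis on $X\subset G$:
\begin{center}
(A)\quad $X$ has trivial stabilizer, $e(X)\neq0$, and $T$ is the maximal\\
torsion free abelian pro-$p$ quotient of $\pi_1(X_{\Kb})$.
\end{center}
The second condition follows from the first \cite{LMW}. The third holds if $G$ is
the generalized Albanese variety of $X$.

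\begin{cor}\label{cor:anabelian}
Let $X\subset G$ and $X'\subset G'$ satisfy {\rm(A)}. Suppose that $G$ satisfies
{\rm(V)}; for example, $G$ may be a torus or an abelian variety with potentially
good reduction. If the \'etale homotopy types of $X$ and $X'$ are isomorphic over
that of $\mathrm{Spec}\,K$, then $X$ and $X'$ are isomorphic over $K$.
\end{cor}

\begin{proof}
The given isomorphism can be made pointed \cite[\S2.2]{SS}. It then gives an
isomorphism $\alpha:\pi_1(X)\to\pi_1(X')$ over $\Gal_K$. It also gives
isomorphisms $\HH^i(X',M)\cong\HH^i(X,\alpha^*M)$, functorial in the finite
$\pi_1(X')$-module $M$. By (A), $\alpha$ induces an isomorphism
$T\rtimes\Gal_K\to T'\rtimes\Gal_K$. This has the form
$(u,\sigma)\mapsto(\phi(u)+c(\sigma),\sigma)$, with $\phi$ equivariant and $c$ a
cocycle. Over $K_\chi$ we therefore have
$\alpha^*\s{L}_{\chi'}\cong\s{L}_\chi\otimes(\chi'\circ c)$.

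Take for $M$ the modules induced from the finite level reductions of
$\s{L}_{\chi'}$ over finite Galois extensions of $K_\chi$, and pass to the limit.
We obtain isomorphisms of $\Gal_{K_\chi}$-modules
$$\HH^i(X'_{\Kb},\s{L}_{\chi'})\cong
\HH^i(X_{\Kb},\s{L}_\chi)\otimes(\chi'\circ c).$$
For a set of $\chi$ of density one, the left side is nonzero exactly when
$i=\dim X'$, and the right side exactly when $i=\dim X$. Hence Theorem
\ref{thm:B} applies, with the cocycle $-c$.
\end{proof}

\begin{rmk}
The proof uses only the $\ell$-adic cohomology of abelian $p$-power covers. We do
not claim that every isomorphism of homotopy types is induced by an isomorphism
of varieties.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{Ax} J. Ax, \emph{Zeros of polynomials over local fields---the Galois
action}, J. Algebra 15 (1970).

\bibitem{BC} L. Berger and P. Colmez, \emph{Th\'eorie de Sen et vecteurs
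localement analytiques}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem{BKT} F. Bogomolov, M. Korotiaev and Y. Tschinkel, \emph{A Torelli
theorem for curves over finite fields}, Pure Appl. Math. Q. 6 (2010).

\bibitem{BV} J. Booher and J. F. Voloch, \emph{Recovering affine curves over
finite fields from $L$-functions}, Pacific J. Math. 314 (2021).

\bibitem{Carlson} M. Carlson, \emph{Elementary anabelian varieties are
anabelian}, arXiv:2604.24898.

\bibitem{Cherry} W. Cherry, \emph{Non-Archimedean analytic curves in abelian
varieties}, Math. Ann. 300 (1994).

\bibitem{CSW} J. Coates, R. Sujatha and J.-P. Wintenberger, \emph{On the
Euler--Poincar\'e characteristics of finite dimensional $p$-adic Galois
representations}, Publ. Math. IH\'ES 93 (2001).

\bibitem{Coleman} R. Coleman, \emph{Hodge--Tate periods and $p$-adic abelian
integrals}, Invent. Math. 78 (1984).

\bibitem{CM} R. Coleman and W. McCallum, \emph{Stable reduction of Fermat curves
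and Jacobi sum Hecke characters}, J. Reine Angew. Math. 385 (1988).

\bibitem{Deligne} P. Deligne, \emph{Applications de la formule des traces aux
sommes trigonom\'etriques}, in SGA $4\frac12$, Lecture Notes in Math. 569 (1977).

\bibitem{FF} L. Fargues and J.-M. Fontaine, \emph{Courbes et fibr\'es vectoriels
en th\'eorie de Hodge $p$-adique}, Ast\'erisque 406 (2018).

\bibitem{Fontaine} J.-M. Fontaine, \emph{Le corps des p\'eriodes $p$-adiques},
Ast\'erisque 223 (1994).

\bibitem{FK} J. Franecki and M. Kapranov, \emph{The Gauss map and a noncompact
Riemann--Roch formula for constructible sheaves on semiabelian varieties}, Duke
Math. J. 104 (2000).

\bibitem{GPP} H. Gao, G. Porat and L. Poyeton, \emph{de Rham theory and locally
analytic vectors}, arXiv:2608.00845.

\bibitem{Hartshorne} R. Hartshorne, \emph{Cohomological dimension of algebraic
varieties}, Ann. of Math. 88 (1968).

\bibitem{Huber} R. Huber, \emph{\'Etale cohomology of rigid analytic varieties
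and adic spaces}, Aspects of Mathematics E30, Vieweg, 1996.

\bibitem{Kramer} T. Kr\"amer, \emph{Perverse sheaves on semiabelian varieties},
Rend. Semin. Mat. Univ. Padova 132 (2014).

\bibitem{Laumon} G. Laumon, \emph{Transformation de Fourier, constantes
d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65
(1987).

\bibitem{Laurent} M. Laurent, \emph{\'Equations diophantiennes exponentielles},
Invent. Math. 78 (1984).

\bibitem{Lepage} E. Lepage, \emph{Resolution of nonsingularities for Mumford
curves}, Publ. Res. Inst. Math. Sci. 49 (2013).

\bibitem{LMW} Y. Liu, L. Maxim and B. Wang, \emph{Perverse sheaves on
semi-abelian varieties}, Selecta Math. 27 (2021).

\bibitem{Mieda} Y. Mieda, \emph{Geometric approach to the explicit local
Langlands correspondence}, preprint (2016).

\bibitem{Mochizuki} S. Mochizuki, \emph{The local pro-$p$ anabelian geometry of
curves}, Invent. Math. 138 (1999).

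\bibitem{NP} M. V. Nori and D. Patel, \emph{Local monodromy of constructible
sheaves}, arXiv preprint (2026).

\bibitem{Porat} G. Porat, \emph{Locally analytic vector bundles on the
Fargues--Fontaine curve}, arXiv:2204.11354.

\bibitem{Poyeton} L. Poyeton, \emph{Locally analytic vectors and rings of
periods}, arXiv:2202.08075.

\bibitem{SS} A. Schmidt and J. Stix, \emph{Anabelian geometry with \'etale
homotopy types}, Ann. of Math. 184 (2016).

\bibitem{ST} P. Schneider and J. Teitelbaum, \emph{Algebras of $p$-adic
distributions and admissible representations}, Invent. Math. 153 (2003).

\bibitem{Sen} S. Sen, \emph{Continuous cohomology and $p$-adic Galois
representations}, Invent. Math. 62 (1980).

\end{thebibliography}
\end{document}
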